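\documentclass[11pt]{amsart}
\usepackage[margin=2.55cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\pr}[1]{\mathbb{P}\left[#1\right]}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ND}{N_{\mathrm{D}}}
\newcommand{\NS}{N_{\mathrm{S}}}
\newcommand{\bad}{\operatorname{bad}}

\title{Colouring Graphs with Polynomially Large Cliques}
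\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine asymptotically the largest chromatic number of a graph with maximum degree $\Delta$ and clique number at most $\Delta^a$, for every $a\in(0,1)$ that is not the reciprocal of an integer. It equals $(1+o(1))\Delta/\lceil 1/a\rceil$. The upper bound is new, and the lower bound comes from Brada\v{c}'s Ramsey graphs. Thus the exponent in the Erd\H{o}s--Szekeres bound is unchanged when the order of the graph is replaced by its maximum degree and one independent set is replaced by a whole colouring. This gives the optimal exponent in a problem of Bonamy, Kelly, Nelson and Postle. The proof runs a local dynamics on a lattice gas at positive temperature and follows its free energy.
\end{abstract}

\maketitle

\section{Introduction}

Ramsey theory and graph colouring often ask the same question at two scales. The first fixes the number of vertices and looks for one independent set. The second fixes only the maximum degree $\Delta$ and looks for a partition into independent sets. Statistical Physics offers a way to pass between them, which is to take a random independent set or colouring and examine it near one vertex. This works very well when neighbourhoods span few edges. Molloy \cite{Mol} coloured triangle-free graphs with $(1+o(1))\Delta/\ln\Delta$ colours, and Hurley and Pirot \cite{HP} extended his bound to locally sparse graphs by a first-moment analysis of uniformly random colourings. Their bounds are sharp up to a factor $2$.

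Excluding a large clique is a much weaker hypothesis than local sparsity. A graph with clique number $\omega=\Delta^{1/10}$ can have neighbourhoods that are almost complete. Ramsey theory nevertheless suggests what to expect. By the theorem of Erd\H{o}s and Szekeres \cite{ES}, any $(\omega+1)^{t-1}$ vertices contain an independent set of size $t$. So if $\omega^{t-1}=o(\Delta)$, then a graph \emph{on $\Delta$ vertices} can be coloured with $(1+o(1))\Delta/t$ colours. Our main result is that a bound on the degree is just as good.

\begin{theorem}\label{thm:main}
Fix an integer $t\ge2$ and $\eps\in(0,1)$, and let $\Delta$ be sufficiently large. If $G$ has maximum degree at most $\Delta$ and $\omega(G)^{t-1}\le\Delta^{1-\eps}$, then
\[
\chi(G)\le(1+\eps)\frac{\Delta}{t}.
\]
\end{theorem}

Both the exponent and the leading constant are best possible. Write $\chi(\Delta,\omega)$ for the largest chromatic number of a graph with maximum degree at most $\Delta$ and clique number at most $\omega$.

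\begin{theorem}\label{thm:stairs}
Fix $a\in(0,1)$ with $1/a\notin\mathbb N$. Then, as $\Delta\to\infty$,
\[
\chi(\Delta,\Delta^a)=(1+o(1))\frac{\Delta}{\lceil1/a\rceil}.
\]
\end{theorem}

The proof works at positive temperature. We allow a random set to span edges, and charge a factor slightly smaller than $1/\omega$ for each of them. The next lemma shows that this charge is enough to remove the edges from any small group of points. It is the only place where the clique number is used to find non-edges, and we prove it at once.

\begin{lemma}[Soft-Core Lemma]\label{lem:soft}
Let $S$ be a graph with clique number at most $\omega$, and let $\alpha,\beta\in(0,1]$. Let $\bX\subseteq V(S)$ be random, with $\pr{\bX=J}$ proportional to
\[
W(J)\coloneqq\prod_{v\in J}x_v\prod_{\{u,v\}\subseteq J}g_{uv},
\]
where all $x_v,g_{uv}$ lie in $[0,1]$, with $g_{uv}\le\alpha$ on edges and $g_{uv}\ge\beta$ on non-edges. Then for every integer $M\ge2$,
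\[
\pr{\bX\text{ spans an edge and }|\bX|\le M}\le\frac{\alpha\omega M^2}{\beta}\,\pr{\bX\ne\varnothing}.
\]
\end{lemma}

\begin{proof}
Fix $J$, and put $z_v\coloneqq x_v\prod_{u\in J}g_{uv}\le1$ for $v\notin J$. The sums below are over vertices outside $J$, and pairs are ordered. The Motzkin--Straus theorem \cite{MS} says that $(\sum_vz_v)^2\le\omega\sum_{u\not\sim v}z_uz_v$, where the pairs $u=v$ are included. Hence
\[
\sum_{u\sim v}W(J\cup\{u,v\})\le\alpha W(J)\Big(\sum_vz_v\Big)^2\le\alpha\omega\Big(\frac1\beta\sum_{u\ne v}W(J\cup\{u,v\})+\sum_vW(J\cup\{v\})\Big).
\]
Sum over all $J$ with $|J|\le M-2$. Every set of size at most $M$ that spans an edge appears on the left. Only non-empty sets appear on the right, each with coefficient at most $\alpha\omega M^2/\beta$.
\end{proof}

Here is an outline of the rest. Adding a new point at a random place gains about $\ln\Delta$ in entropy. If the point has at most $t-1$ occupied neighbours, it costs about $(t-1)\ln\omega$ in energy, which is less. So the gas prefers to grow until it has density about $t/\Delta$.

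Lemma~\ref{lem:soft} controls only the edges that lie in dense spots of the graph. We forbid the other edges outright. To keep room for new points, we choose the future insertion sites in advance and keep the gas away from them along those edges. The free energy then shows that almost every vertex is occupied with the desired probability. A fixed-point argument improves ``almost every'' to ``every''. Since the process is local, the Lov\'asz Local Lemma turns independent samples into a colouring.

\subsection{Organisation of Paper}
Section~\ref{sec:context} reviews earlier work and states the sampling theorem behind Theorem~\ref{thm:main}. We define the random process in Subsection~\ref{sec:process} and analyse its free energy in Subsection~\ref{sec:energy}. The sampling theorem is proved in Subsection~\ref{sec:fixed} and Theorem~\ref{thm:main} in Subsection~\ref{sec:colour}. Subsection~\ref{sec:constructions} gives the lower bounds. Three routine lemmas are proved in the Appendix.

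\section{Context and Statement of Results}\label{sec:context}

Graphs are finite and simple. We write $N(v)$ and $N[v]$ for the open and closed neighbourhoods of $v$, and $e(X)$ for the number of edges spanned by $X$. For a function $y$ on the vertices, $y(S)\coloneqq\sum_{v\in S}y_v$. Entropy is denoted by $\Ent$ and uses natural logarithms.

\subsection{Colouring Without Large Cliques}
The function $\chi(\Delta,\omega)$ has mostly been studied at its two ends. For large $\omega$, Reed \cite{Reed} conjectured that it is at most $\lceil(\Delta+1+\omega)/2\rceil$. The best general bound of this form that we know is $\lceil\frac34(\Delta+1)+\frac14\omega\rceil$, from \cite{Pal}. For fixed $\omega$, Alon, Krivelevich and Sudakov \cite{AKS} conjectured the order $\Delta/\ln\Delta$, and this was recently proved by OpenAI \cite{OAI}. Davies, Dhawan, Methuku, Nguyen and Seo \cite{DDMNS} obtained a fractional version with linear dependence on $\omega$. A bound of order $\omega\Delta/\ln\Delta$ gives nothing once $\omega\ge\ln\Delta$.

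The range in between was taken up by Bonamy, Kelly, Nelson and Postle \cite{BKNP}, who proved that $\chi(\Delta,\omega)=O(\Delta\sqrt{\ln\omega/\ln\Delta})$. The constant was improved by Davies, Kang, Pirot and Sereni \cite{DKPS} using local occupancy in the hard-core model. The problem considered in \cite{BKNP} is how small the clique number must be to force $\chi\le\Delta/c$, and it is shown there that $\omega\le\Delta^{1/(72c)^2}$ suffices. We determine the exponent for every $c\ge 2$.

\begin{corollary}\label{cor:bknp}
Fix $c\ge2$ and $\eps>0$. For all sufficiently large $\Delta$,
\[
\chi\big(\Delta,\Delta^{1/\lfloor c\rfloor-\eps}\big)\le\frac\Delta c<\chi\big(\Delta,\Delta^{1/\lfloor c\rfloor+\eps}\big).
\]
\end{corollary}

For example, when $\omega=\Delta^{0.4}$ the bounds above give $(3/4+o(1))\Delta$, while the truth is $(1/3+o(1))\Delta$. The case $t=2$ of Theorem~\ref{thm:main} gives Reed's bound asymptotically whenever $\omega\le\Delta^{1-\eps}$.

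\subsection{Ramsey Numbers}
For triangle-free graphs, the factor $2$ between the upper and lower bounds on $\chi$ is tied to the unknown constant in $R(3,x)$. There is no such gap in Theorem~\ref{thm:stairs}, because only the exponent of the Ramsey number matters. That exponent is now known.

\begin{theorem}[Brada\v{c} \cite{Bra}]\label{thm:bradac}
For each fixed $s\ge3$ we have $R(s,x)\ge x^{s-1-o(1)}$ as $x\to\infty$.
\end{theorem}

So complements of Ramsey graphs on $\Delta+1$ vertices are asymptotically extremal among all graphs of maximum degree $\Delta$. We do not determine the behaviour at the jumps $a=1/s$. Our proof also does not give list colourings or an efficient algorithm, and it treats $t$ as fixed.

\subsection{Local Sampling}
We split the edges of a graph into \emph{dense} and \emph{sparse} ones, and write $\ND(v)$ and $\NS(v)$ for the two kinds of neighbours of $v$. We put $\NS[v]\coloneqq\NS(v)\cup\{v\}$, and call $|\ND(v)|$ the \emph{dense degree} of $v$.

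\begin{definition}
Let $C\ge1$, let $d$ be large, and put $k\coloneqq\lceil2\ln\ln d\rceil$. A \emph{$(d,C)$-layout} of a graph $H$ is such a splitting, together with an indexed family of non-empty vertex sets called \emph{blocks}, with the following properties.
\begin{enumerate}[(L1)]
\item Every vertex has degree at most $Cd$ and dense degree at most $d$.
\item Every block has at most $Cd$ vertices, every vertex lies in at least one and at most $k$ blocks, and every dense edge lies inside a block.
\item For every vertex $u$ we have $\sum_z|\NS[z]\cap N(u)|^2\le d^3k^{-1/3}$.
\end{enumerate}
\end{definition}

Let $H^*$ be the graph joining two vertices if they are adjacent in $H$ or share a block. Its maximum degree is at most $2kCd$. A random set $\bJ$ is \emph{$R$-local} if it is generated from independent random variables attached to the vertices, in such a way that the event $v\in\bJ$ depends only on the variables within distance $R$ of $v$ in $H^*$.

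\begin{theorem}\label{thm:sample}
Fix $t\ge2$, $\eps\in(0,1/10)$ and $C\ge1$. There is a constant $A$ such that the following holds for all large $d$. Suppose that $H$ has a $(d,C)$-layout and $\omega(H)^{t-1}\le d^{1-\eps}$. Then there are random independent sets $\bJ_1,\dots,\bJ_N$, with $N\le\ln^Ad$, such that each is $(d\ln^Ad)$-local, each has at most $\ln^Ad$ vertices in every block, and
\[
\frac1N\sum_{i=1}^N\pr{v\in\bJ_i}\ge(1-5\eps)\frac td\qquad\text{for every }v\in V(H).
\]
\end{theorem}

Several ingredients come from earlier work. The blocks are the dense spots of Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi \cite{HKPSSS}. Entropy production is used to extract local equilibrium from a slowly mixing chain by Liu, Mohanty, Raghavendra, Rajaraman and Wu \cite{LMRRW}. Reserving future sites is similar in spirit to dependent random choice \cite{FS}. Deng, Tang and Yang \cite{DTY} passed from a local sampling rule to a colouring by means of weight levels, Brouwer's theorem and a degree reduction, the last of which they credit to Bowen, M\'ath\'e and Pikhurko. Subsections~\ref{sec:fixed} and~\ref{sec:colour} adapt their scheme.

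\section{Technical Results and Proofs}

Until the end of Subsection~\ref{sec:fixed}, $H$ is as in Theorem~\ref{thm:sample}, with vertex set $V$ and clique number $\omega$. We fix a further constant $\zeta\in(0,1)$, to be chosen in Subsection~\ref{sec:fixed}. Asymptotic notation refers to $d\to\infty$ with $t,\eps,C,\zeta$ fixed, and is uniform in everything else.

\subsection{The process}\label{sec:process}
Define the constants
\[
\tau\coloneqq(1-\eps)t,\quad\eta\coloneqq\frac{\eps}{8(C+1)},\quad\zeta'\coloneqq\frac{\eps\zeta}{12t},\quad T\coloneqq\Big\lceil\frac{30t^2}{\eps^2\eta\zeta}\Big\rceil,\quad K\coloneqq\frac{100T}{\eps\zeta'^2},
\]
and $s_j\coloneqq\exp(-4C\sum_{j<i\le T}K/s_i)$ for $j=T,T-1,\dots,1$. Let $p$ be a prime between $\ln^5d$ and $2\ln^5d$, and put
\[
b\coloneqq\ln\omega+\frac{\eps}{4t}\ln d,\qquad M\coloneqq\lceil\ln^2d\rceil,\qquad\xi\coloneqq\frac1{12Ck^2d},\qquad w\coloneqq\Big\lfloor\frac1{4k\xi}\Big\rfloor.
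\]
The process has $T$ stages. It depends on deterministic \emph{parameters} $y_v^j\in[0,1]$ and $\lambda_v^{j,\ell}\in[0,1]$, for $v\in V$, $j\in[T]$ and $\ell\in[p]$. All random choices below are made independently.

\subsubsection*{The plan}
For $j\in[T]$, let $\bP_j$ contain each vertex with probability $K/(s_jd)$. For $0\le j\le T$ let
\[
\bV_j\coloneqq\{v:\NS[v]\cap\bP_i=\varnothing\text{ for all }i>j\}.
\]
For $j\in[T]$ we have $s_j(v)\coloneqq\pr{v\in\bV_j}\ge s_j$ by (L1). Form $\bY_j$ by keeping each $v\in\bP_j\cap\bV_j$ with probability $y_v^js_j/s_j(v)$. Form $\bI_j$ by keeping each vertex of $\bY_j$ with probability $\eta/K$. Thus $\pr{v\in\bI_j}=\eta y^j_v/d$. The vertices of $\bI_j$ are the candidates for insertion at the end of stage $j$.

Let $\bO_j$ be the set of vertices $u$ such that
\begin{equation}\label{eq:over}
|\ND(u)\cap\bY_j|>\frac Kd\,y^j(\ND(u))+\zeta'K+\Theta_{u,j},
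\end{equation}
where $\Theta_{u,j}$ is uniform in $[0,1]$. This last term makes all probabilities continuous in the parameters. For $j\in[T+1]$ put
\[
\bU_j\coloneqq\bV_{j-1}\setminus\bigcup_{i\ge j}\bO_i\qquad\text{and}\qquad\Xi_j\coloneqq(\bP_i,\bY_i,\bO_i)_{i\ge j}.
\]
Then $\bU_1\subseteq\dots\subseteq\bU_{T+1}=V$, and $\bU_j$ is determined by $\Xi_j$. The gas will know $\bY_j$ in advance, but not $\bI_j$.

\subsubsection*{Sweeps}
A set $X$ is \emph{admissible} in stage $j$ if $X\subseteq\bU_j$ and $X$ spans no sparse edge. We call its elements \emph{points}. Its energy is
\[
\cE_j(X)\coloneqq b\,e(X)+2^{-j}\sum_B|X\cap B|^2,
\]
where the sum is over all blocks. A \emph{round} with fugacities $\lambda\in[0,1]^V$ acts on an admissible set $X$ as follows. Activate each block with probability $\xi$. For each active block $B$, let
\[
S_B\coloneqq\{v\in B\cap\bU_j:\text{no other active block meets }N_{H^*}[v]\},
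\]
and let $S$ be the union of these sets. Replace $X$ by a random admissible set $X'$ that agrees with $X$ outside $S$, chosen with probability proportional to $\e^{-\cE_j(X')}\prod_{v\in X'\cap S}\lambda_v$. No edge or block meets two different sets $S_B$, so they are resampled independently. A \emph{sweep} consists of $w$ rounds with the same fugacities.

\subsubsection*{Stages}
Start with $\bX^{1,0}\coloneqq\varnothing$. In stage $j$, obtain $\bX^{j,\ell}$ from $\bX^{j,\ell-1}$ by a sweep with fugacities $\lambda^{j,\ell}$, for $\ell\in[p]$. Choose a \emph{length} $L_j$ uniformly from $\{0,\dots,p-1\}$, and set $\bX^j\coloneqq\bX^{j,L_j}$. The \emph{output} $\bJ^j$ of the stage is the set of isolated vertices of $H[\bX^j]$.

Finally, let $\bI'_j$ be the set of $z\in\bI_j\cap\bU_{j+1}$ that have at most $t-1$ neighbours in $\bX^j$ and none in $\bI_j$. Put
\[
\bX^{j+1,0}\coloneqq\bX^j\cup\bI'_j.
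\]
Since $\bX^j\subseteq\bV_{j-1}$, it avoids $\NS[z]$ for every $z\in\bI_j$. So this union is disjoint, and is admissible in stage $j+1$.

Each round increases the radius of dependence by $O(1)$. Hence, once the lengths are fixed, every $\bJ^j$ is $O(Tpw)$-local, and $Tpw=O(d\ln^6d)$. The next two lemmas hold for all parameters and are proved in the Appendix.

\begin{lemma}\label{lem:plan}
If $y_z^j>0$, then $\pr{z\notin\bU_{j+1}\text{ or }N(z)\cap\bI_j\ne\varnothing\mid z\in\bI_j}\le\eps/2$.
\end{lemma}

\begin{lemma}\label{lem:heavy}
For any fixed lengths and any block $B$, the probability that $B$ ever contains more than $M$ points is at most $d^{-20}$.
\end{lemma}

\subsection{Free energy}\label{sec:energy}
Write $\rho_v^{j,\ell}\coloneqq\pr{v\in\bX^{j,\ell}}$ and $\rho_v^j\coloneqq\pr{v\in\bX^j}$, where the lengths are random. A \emph{demand} is a function $c\colon V\to[0,\tau/d]$. We say that the parameters are \emph{tuned} to $c$ if the following hold for every vertex $v$.
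\begin{enumerate}[(T1)]
\item We always have $\rho_v^{j,\ell}\le c_v$, with equality whenever $\ell\ge1$ and $\lambda_v^{j,\ell}<1$.
\item For every $j\in[T]$ we have $y_v^j=(c_v-\rho_v^j)d/t$.
\end{enumerate}
The aim of this subsection is to show that tuned parameters meet almost all of the demand.

\begin{proposition}\label{prop:average}
Suppose that the parameters are tuned to a demand $c$ whose support has $n$ vertices. Then $\pr{v\in\bJ^j}\le c_v$ for all $v$ and $j$, and
\[
\frac1T\sum_{j=1}^T\E|\bJ^j|\ge c(V)-\frac{\zeta n}{d}.
\]
\end{proposition}

We keep these hypotheses throughout the subsection and put $\nu\coloneqq n\ln d/d$. The \emph{free energy} of a random admissible set in stage $j$ is
\[
F_j(\bX)\coloneqq\Ent(\bX\mid\Xi_j)-\E\,\cE_j(\bX).
\]
By (T1) and the subadditivity of entropy,
\begin{equation}\label{eq:top}
F_j(\bX^{j,\ell})\le\sum_vc_v\ln(\e/c_v)\le2t\nu.
\end{equation}
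We show that sweeps raise the free energy as long as there are many edges, and that insertions raise it as long as much demand is unmet. Let $\bad(X)$ be the number of non-isolated vertices of $H[X]$.

\begin{lemma}\label{lem:sweep}
For $j\in[T]$ and $\ell\in[p]$,
\[
F_j(\bX^{j,\ell})-F_j(\bX^{j,\ell-1})\ge\max\Big\{0,\ \frac{\E\bad(\bX^{j,\ell-1})}{20kM}-nd^{-1-\eps/(8t)}\Big\}.
\]
\end{lemma}

\begin{proof}
Write $\lambda\coloneqq\lambda^{j,\ell}$, and let $\bX_0,\dots,\bX_w$ be the successive states of the sweep. Given two vertices, the probability that no block containing either of them is activated during the sweep is at least $1-2k\xi w\ge1/2$. So a point present at any time survives to the end with probability at least $1/2$, and the same holds for an edge. For every $r$ this gives
\begin{equation}\label{eq:persist}
\pr{v\in\bX_r}\le2c_v\qquad\text{and}\qquad\E\bad(\bX_r)\ge\tfrac12\E\bad(\bX_0).
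\end{equation}

If $\lambda_v=0$, then the sweep never adds $v$, and removes it with positive probability if it is present. Together with (T1) this forces $c_v=0$, so such vertices never occur and we ignore them. Define
\[
F^\lambda(\bX)\coloneqq F_j(\bX)+\sum_v\pr{v\in\bX}\ln\lambda_v.
\]
Whenever $\ln\lambda_v<0$, (T1) gives $\rho_v^{j,\ell}=c_v\ge\rho_v^{j,\ell-1}$. Hence $F_j$ increases over the sweep by at least as much as $F^\lambda$ does.

Consider the round from $\bX_r$ to $\bX_{r+1}$. Condition on $\Xi_j$, on the active blocks and on $\bX_r\setminus S$. Let $\mu$ and $\mu^*$ be the conditional laws of $\bX_r\cap S$ and $\bX_{r+1}\cap S$. The active blocks are independent of $(\bX_r,\Xi_j)$, and conditioning on them can only lower the entropy of $\bX_{r+1}$. So the chain rule gives
\begin{equation}\label{eq:kl}
F^\lambda(\bX_{r+1})-F^\lambda(\bX_r)\ge\E\,D(\mu\,\|\,\mu^*)\ge0,
\end{equation}
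where $D$ denotes relative entropy.

Under $\mu^*$ the restrictions to the sets $S_B$ are independent. Each has the form in Lemma~\ref{lem:soft}, with $\alpha=\e^{-b}$ and $\beta=\e^{-k}$, because two vertices share at most $k$ blocks. Let $\mathcal A_B$ be the event that the restriction to $S_B$ spans an edge and has at most $M$ points. Let $\mathcal N_B$ be the event that it is non-empty. Then
\[
2\mu^*(\mathcal A_B)\le\theta\,\mu^*(\mathcal N_B),\qquad\text{where }\theta\coloneqq2\e^{k-b}\omega M^2=d^{-\eps/(4t)+o(1)}.
\]
The function $f_B\coloneqq\mathbf 1_{\mathcal A_B}-\theta\mathbf 1_{\mathcal N_B}$ therefore satisfies
\[
\E_{\mu^*}\e^{f_B}\le1-\mu^*(\mathcal N_B)+\e^{-\theta}(1+\theta)\mu^*(\mathcal N_B)\le1.
\]
We apply the variational inequality $D(\mu\|\mu^*)\ge\E_\mu f-\ln\E_{\mu^*}\e^f$ to $f=\sum_Bf_B$, and obtain
\begin{equation}\label{eq:dv}
D(\mu\,\|\,\mu^*)\ge\sum_{B\text{ active}}\big(\mu(\mathcal A_B)-\theta\mu(\mathcal N_B)\big).
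\end{equation}

Call a block \emph{light} if it has at most $M$ points of $\bX_r$. Suppose that a light block $B$ contains an edge $uv$ of $H[\bX_r]$. At most $6Ck^2d$ blocks meet $N_{H^*}[u]\cup N_{H^*}[v]$. So with probability at least $\xi/2$ the block $B$ is active and $u,v\in S_B$, in which case $\mathcal A_B$ holds for $\bX_r$.

Every edge of $H[\bX_r]$ is dense, and so lies in a block. At most $kn$ blocks meet the support of $c$, so by Lemma~\ref{lem:heavy} the expected number of points in blocks that are not light is at most $nd^{-10}$. Thus the expected number of light blocks containing an edge is at least $(\E\bad(\bX_r)-nd^{-10})/M$. Also, the expected number of active blocks for which $\mathcal N_B$ holds for $\bX_r$ is at most $k\xi\E|\bX_r|$. By \eqref{eq:persist}, \eqref{eq:kl} and \eqref{eq:dv}, the round increases $F^\lambda$ by at least
\[
\xi\Big(\frac{\E\bad(\bX_0)}{4M}-nd^{-10}-\frac{2\theta ktn}{d}\Big).
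\]
We sum over the $w$ rounds and use $1/(5k)\le\xi w\le1/(4k)$.
\end{proof}

\begin{lemma}\label{lem:insert}
For $j\in[T]$ we have
\begin{align}
\E|\bI_j'|&\ge\frac\eta d\Big(\frac\eps2\,y^j(V)-2\zeta'n\Big),\label{eq:many}\\
F_{j+1}(\bX^{j+1,0})&\ge F_j(\bX^j)+\frac{\eps\ln d}{2}\,\E|\bI_j'|-o(\nu).\label{eq:gain}
\end{align}
\end{lemma}

\begin{proof}
Given $\Xi_j$, the sets $\bI_j$ and $\bX^j$ are independent. All edges between them are dense, and $\bX^j$ avoids $\bO_j$. So \eqref{eq:over} gives
\begin{align*}
\E\sum_{z\in\bI_j}|N(z)\cap\bX^j|&=\frac\eta K\,\E\sum_{u\in\bX^j}|\ND(u)\cap\bY_j|\\
&\le\eta\sum_u\rho_u^j\Big(\frac{y^j(\ND(u))}{d}+2\zeta'\Big)\le\frac{\eta\tau}{d}\big(y^j(V)+2\zeta'n\big).
\end{align*}
In the last step we used $\rho^j(\ND(v))\le\tau$ for every $v$, which follows from (L1) and (T1). Hence the expected number of $z\in\bI_j$ with at least $t$ neighbours in $\bX^j$ is at most $\frac\eta d((1-\eps)y^j(V)+2\zeta'n)$. Since $\E|\bI_j|=\eta y^j(V)/d$, Lemma~\ref{lem:plan} now gives \eqref{eq:many}.

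We turn to the entropy. Write $\Xi\coloneqq\Xi_{j+1}$, $\bX'\coloneqq\bX^{j+1,0}$ and $\bI_j''\coloneqq\bI_j\setminus\bI_j'$. The pair $(\bX^j,\bI_j)$ can be recovered from $(\bX',\bI_j',\bI_j'')$, and $\bI'_j\subseteq\bX'$. Therefore
\[
\Ent(\bX^j,\bI_j\mid\Xi)\le\Ent(\bX'\mid\Xi)+\E|\bX'|\ln2+\Ent(\bI_j''\mid\Xi).
\]
On the other hand, the conditional independence noted above gives
\[
\Ent(\bX^j,\bI_j\mid\Xi)\ge\Ent(\bI_j\mid\Xi)+\Ent(\bX^j\mid\bI_j,\Xi_j)=\Ent(\bI_j\mid\Xi)+\Ent(\bX^j\mid\Xi_j).
\]
Given $\Xi$, the set $\bI_j$ has a product law $Q$ with marginals $q_v\le1/(s_jd)$, and by (T2) these vanish outside the support of $c$. We have $\Ent(\bI_j\mid\Xi)=-\E\ln Q(\bI_j)$, while Gibbs' inequality gives $\Ent(\bI_j''\mid\Xi)\le-\E\ln Q(\bI_j'')$. The difference between these two entropies is thus at least $\E\sum_{v\in\bI'_j}\ln\frac{1-q_v}{q_v}$. Altogether,
\begin{equation}\label{eq:ent}
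\Ent(\bX'\mid\Xi_{j+1})\ge\Ent(\bX^j\mid\Xi_j)+(\ln d-O(1))\,\E|\bI_j'|-O(n/d).
\end{equation}

For the energy we use $(x+x')^2/2\le x^2+x'^2$ in each block, which gives
\[
\cE_{j+1}(\bX')\le\cE_j(\bX^j)+(t-1)b\,|\bI_j'|+\sum_B|\bI_j\cap B|^2.
\]
By (L2) and the bound on $q_v$, the last sum has expectation $O(kn/d)=o(\nu)$. The hypothesis on $\omega$ gives $(t-1)b\le(1-3\eps/4)\ln d$. Subtracting from \eqref{eq:ent} proves \eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:average}]
The first assertion follows from (T1). Conditioning on $L_j$ can only lower entropy, so Lemma~\ref{lem:sweep} gives
\[
F_j(\bX^j)\ge\frac1p\sum_{\ell=0}^{p-1}F_j(\bX^{j,\ell})\ge F_j(\bX^{j,0}).
\]
We start from $F_1(\bX^{1,0})=0$ and combine this with \eqref{eq:gain}, stage by stage. It follows that $F_j(\bX^{j,0})\ge-o(\nu)$ for every $j$. By \eqref{eq:top} applied to $\bX^{T+1,0}$, it also follows that $\sum_j\E|\bI_j'|\le6tn/(\eps d)$. Now (T2) and \eqref{eq:many} yield
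\[
c(V)-\frac1T\sum_j\E|\bX^j|=\frac{t}{dT}\sum_jy^j(V)\le\Big(\frac{12t^2}{\eps^2\eta T}+\frac{4t\zeta'}{\eps}\Big)\frac nd\le\frac{3\zeta n}{4d}.
\]
The $p$ sweeps of stage $j$ raise the free energy by at most $3t\nu$ in total. So by Lemma~\ref{lem:sweep},
\[
\E\bad(\bX^j)=\frac1p\sum_{\ell=0}^{p-1}\E\bad(\bX^{j,\ell})\le20kM\Big(\frac{3t\nu}{p}+nd^{-1-\eps/(8t)}\Big)=o(n/d).
\]
As $|\bJ^j|=|\bX^j|-\bad(\bX^j)$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sample}}\label{sec:fixed}
Proposition~\ref{prop:average} allows a small set of neglected vertices. We deal with them by giving each vertex a level, running the process separately on bands of levels, and letting higher bands take priority. One application of Brouwer's theorem chooses the levels and tunes all the parameters.

Put $\Lambda\coloneqq\lceil(1+Ct)/\eps\rceil$ and $\zeta\coloneqq\eps\e^{-\Lambda}$. Fix $h_{\max}$ with $\e^{h_{\max}}>d|V|/\eps$, and let $\phi(x)\coloneqq\max\{0,\min\{1,x,\Lambda-x\}\}$. Given \emph{levels} $h\in[0,h_{\max}]^V$, an \emph{offset} $o\in\{0,\dots,\Lambda-1\}$ and a \emph{band} $g\in\mathbb Z$, define the demand
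\[
c_v^{o,g}\coloneqq\frac\tau d\,\phi(h_v-o-g\Lambda).
\]
We keep only the finitely many bands for which this can be non-zero. For a fixed offset, different bands have disjoint supports. Since $\sum_{i\in\mathbb Z}\phi(x-i)=\Lambda-1$ for all $x$, we have
\begin{equation}\label{eq:unity}
\frac1\Lambda\sum_{o,g}c_v^{o,g}=\Big(1-\frac1\Lambda\Big)\frac\tau d.
\end{equation}

Give each pair $(o,g)$ its own parameters. An \emph{index} is a tuple $(o,j,x,x')$ with $o$ an offset, $j\in[T]$ and $x,x'\in\mathbb Z_p^T$. There are $N=\Lambda Tp^{2T}$ indices. For a given index, run the process independently for each band $g$, with the parameters of $(o,g)$ and with lengths $x+gx'\bmod p$. Let $\bJ_g$ be its output at stage $j$. Let $\bJ$ consist of the vertices that lie in some $\bJ_g$ and have no neighbour in any $\bJ_{g'}$ with $g'>g$. This is an independent set, and it is $O(d\ln^6d)$-local. Let $\sigma_v$ be the average of $\pr{v\in\bJ}$ over all indices.

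For uniformly random $x,x'$, the lengths of each band are uniform. The lengths of bands $g$ and $g'$ are independent unless $g\equiv g'\pmod p$.

\subsubsection*{The fixed point}
Put $\sigma^*\coloneqq(1-4\eps)t/d$, and write $[\,\cdot\,]_0^u$ for truncation to the interval $[0,u]$. Update all levels and all parameters simultaneously by
\[
h_v\mapsto[h_v+\sigma^*-\sigma_v]_0^{h_{\max}},\qquad\lambda_v^{j,\ell}\mapsto[\lambda_v^{j,\ell}+c_v-\rho_v^{j,\ell}]_0^1,\qquad y_v^j\mapsto[(c_v-\rho_v^j)d/t]_0^1,
\]
where $c$ and $\rho$ refer to the pair $(o,g)$ in question. This is a continuous map from a finite-dimensional box to itself, so it has a fixed point. We work at that point from now on.

We claim that the parameters of each pair $(o,g)$ are tuned to $c=c^{o,g}$. We first prove $\rho_v^{j,\ell}\le c_v$ by induction along the process. For $\ell\ge1$ this follows from the fixed-point equation if $\lambda_v^{j,\ell}>0$. If $\lambda_v^{j,\ell}=0$, it holds because the sweep cannot add $v$. At the end of stage $j$ we thus have $\rho_v^j\le c_v$, which gives (T2), and then $\rho_v^{j+1,0}\le\rho_v^j+\eta y_v^j/d\le c_v$. Finally, $\lambda_v^{j,\ell}<1$ forces $\rho_v^{j,\ell}\ge c_v$. This proves the claim.

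\subsubsection*{A weighted bound}
Put $\pi_v\coloneqq\e^{h_v}$. On the support of $c^{o,g}$ these weights differ by a factor of at most $\e^\Lambda$. So Proposition~\ref{prop:average} and \eqref{eq:unity} give, on average over the indices,
\[
\E\,\pi\Big(\bigcup_g\bJ_g\Big)\ge\Big(\Big(1-\frac1\Lambda\Big)\tau-\e^\Lambda\zeta\Big)\frac{\pi(V)}d.
\]
It remains to bound the weight lost when some $v\in\bJ_g$ has a neighbour $u\in\bJ_{g'}$ with $g'>g$. Fix an edge $uv$ with $h_u>h_v$. Its ends lie in different bands for at most $h_u-h_v+1$ offsets. For such an offset, if $g\not\equiv g'\pmod p$, then independence shows that both ends are output with probability at most $(\tau/d)^2$. Since $\pi_v(h_u-h_v+1)\le\pi_u$, these cases cost at most $C\tau^2\pi(V)/(\Lambda d)$ in total. If $g\equiv g'\pmod p$, then $\pi_v\le\e^{1-p}\pi_u$, and these cases cost $o(\pi(V)/d)$. By the choice of $\Lambda$ and $\zeta$, we obtain
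\[
\sum_v\pi_v\sigma_v\ge\big((1-2\eps)t-\eps-o(1)\big)\frac{\pi(V)}d\ge\Big(\sigma^*+\frac{\eps t}d\Big)\pi(V).
\]
At the fixed point, $h_v>0$ implies $\sigma_v\le\sigma^*$. So the left-hand side is at most $\sigma^*\pi(V)+|V|$, and hence $\pi(V)\le d|V|/\eps$. Thus $h_v<h_{\max}$ for every $v$. The fixed-point equation now gives $\sigma_v\ge\sigma^*$ for every $v$.

\subsubsection*{The blocks}
Fix an index and a block $B$. The variables $|\bJ_g\cap B|$ are independent. Their sum has mean at most $NCt$, since its average over the $N$ indices is at most $Ct$. At most $Cd$ of them can be non-zero, and by Lemma~\ref{lem:heavy} each exceeds $M$ with probability at most $d^{-20}$. Chernoff's bound, applied to the variables truncated at $M$, gives
\[
\pr{|\bJ\cap B|>6NCt+M^2}\le d^{-10}.
\]
Delete from $\bJ$ every vertex that lies in a block with more than $6NCt+M^2$ vertices of $\bJ$. This lowers each $\sigma_v$ by at most $kd^{-10}$ and adds $1$ to the radius. The $N$ resulting random sets satisfy Theorem~\ref{thm:sample}.\qed

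\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:colour}
We use the following lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:layout}
Fix $\delta\in(0,1/10)$ and $\gamma\in(0,1)$. Let $\Delta$ be large, and put $k_0\coloneqq\lceil\ln\ln\Delta\rceil$ and $m\coloneqq\lceil\Delta^\delta\rceil$. Every graph $G$ of maximum degree at most $\Delta$ has a splitting into dense and sparse edges, and a family of blocks, with the following properties.
\begin{enumerate}[\rm(i)]
\item Every block has at most $2\Delta$ vertices, every vertex lies in at least one and at most $k_0$ blocks, and every dense edge lies inside a block.
\item Every set of at most $2\Delta$ vertices spans fewer than $2\Delta^2/k_0$ sparse edges.
\item Suppose that $G[W]$ has dense degrees at most $D$, where $\gamma\Delta\le D\le\Delta$. Then $W$ can be partitioned into $m$ parts, on each of which the splitting and the blocks restrict to a $(d,3/\gamma)$-layout, where $d\coloneqq(D+\Delta/k_0)/m$.
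\end{enumerate}
\end{lemma}

We also need the theorem of Alon, Krivelevich and Sudakov \cite{AKS}: if a graph has maximum degree at most $\Delta$ and every neighbourhood spans at most $\Delta^2/f$ edges, where $2\le f\le\Delta^2$, then its chromatic number is $O(\Delta/\ln f)$. See \cite{HP} for a version with leading constant $1$.

Let $G$, $t$ and $\eps$ be as in Theorem~\ref{thm:main}, and put $\delta\coloneqq\eps/20$. Choose a constant $\gamma>0$ so small that this theorem, with $f=1/\gamma$, gives at most $\delta\Delta/t$ colours. Apply Lemma~\ref{lem:layout}. We colour $G$ in steps, using fresh colours in each step to reduce the dense degree of the uncoloured part.

Suppose that the uncoloured set $W$ induces dense degrees at most $D$, where $\gamma\Delta\le D\le\Delta$. Partition $W$ as in (iii). We have $d\ge\Delta^{1-2\delta}$, so $\omega(G)^{t-1}\le d^{1-\delta}$. Thus Theorem~\ref{thm:sample} applies to each part, with $\delta$ in place of $\eps$. In each part we take independent samples, equally many from each of its $N$ laws, and we let their number be the least multiple of $N$ that is at least $\delta d/((1-5\delta)t)$. Each sample gets a fresh colour, and a vertex covered several times keeps one of its colours. The step uses
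\[
(1+o(1))\frac{\delta D}{(1-5\delta)t}
\]
colours, and each vertex of $W$ stays uncoloured with probability at most $\e^{-\delta}$.

For $v\in W$, let $\mathbf Z_v$ count the dense neighbours of $v$ in $W$ that stay uncoloured. Then $\E\mathbf Z_v\le(1-\delta+\delta^2)D$. These neighbours lie in the at most $k_0$ blocks containing $v$, so changing one sample changes $\mathbf Z_v$ by at most $k_0\ln^Ad$. There are at most $\Delta$ samples, and McDiarmid's inequality gives
\[
\pr{\mathbf Z_v>(1-\delta+2\delta^2)D}\le\exp\big(-\Delta^{1-o(1)}\big).
\]
This event is determined by the variables within distance $d\ln^Ad+1$ of $v$ in $G^*$, a graph of maximum degree at most $3k_0\Delta$. So it is mutually independent of all but $\exp(\Delta^{1-\delta+o(1)})$ of the other such events. By the Lov\'asz Local Lemma there is an outcome in which none of them occurs. We may therefore replace $D$ by $(1-\delta+2\delta^2)D$.

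We start from $D=\Delta$ and stop once $D<\gamma\Delta$, which takes a bounded number of steps. Summing the geometric series, we have used at most
\[
(1+o(1))\frac{\Delta}{(1-5\delta)(1-2\delta)t}\le(1+12\delta)\frac\Delta t
\]
colours. By (ii), each neighbourhood in the remaining graph spans at most $\gamma\Delta^2/2+2\Delta^2/k_0\le\gamma\Delta^2$ edges. So a further $\delta\Delta/t$ colours suffice, and $\chi(G)\le(1+\eps)\Delta/t$.\qed

\subsection{Constructions}\label{sec:constructions}

\begin{proposition}\label{prop:lower}
Fix an integer $t\ge2$ and $a>1/t$. Then $\chi(\Delta,\Delta^a)\ge(\Delta+1)/t$ for all large $\Delta$.
\end{proposition}

\begin{proof}
Theorem~\ref{thm:bradac} gives $R(t+1,\lfloor\Delta^a\rfloor)\ge\Delta^{at-o(1)}>\Delta+1$. So there is a graph on $\Delta+1$ vertices with clique number less than $\Delta^a$ and independence number at most $t$. Its maximum degree is at most $\Delta$, and its chromatic number is at least $(\Delta+1)/t$.
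\end{proof}

\begin{proof}[Proofs of Theorem~\ref{thm:stairs} and Corollary~\ref{cor:bknp}]
For the theorem, put $t\coloneqq\lceil1/a\rceil$. Then $a(t-1)<1<at$, so Proposition~\ref{prop:lower} applies, and Theorem~\ref{thm:main} applies for every sufficiently small $\eps$. For the corollary, use Theorem~\ref{thm:main} with $t=\lfloor c\rfloor+1>c$ and Proposition~\ref{prop:lower} with $t=\lfloor c\rfloor$.
\end{proof}

\appendix

\section{Remaining Proofs}

\begin{proof}[Proof of Lemma~\ref{lem:plan}]
For $i\in[T]$ and $S\subseteq N(z)$, put
\[
\mathbf m_i(S)\coloneqq\frac1d\sum_{v\in S}\frac{y_v^i\,\mathbf 1[v\in\bV_i]}{s_i(v)},
\]
which has mean $y^i(S)/d$. With $q\coloneqq\prod_{i'>i}(1-K/(s_{i'}d))=1-O(1/d)$, any two vertices $v,v'$, equal or not, satisfy
\[
\frac{\pr{v,v'\in\bV_i}}{s_i(v)s_i(v')}=q^{-|\NS[v]\cap\NS[v']|}=1+O\Big(\frac{|\NS[v]\cap\NS[v']|}{d}\Big).
\]
So the variance of $\mathbf m_i(S)$ is $O(d^{-3}\sum_x|\NS[x]\cap N(z)|^2)$, which is $o(1)$ by (L3). Hence, with probability $1-o(1)$,
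\begin{equation}\label{eq:conc}
\mathbf m_i(S)\le\frac{y^i(S)}d+\frac{\zeta'}2.
\end{equation}
This remains true after conditioning on $z\in\bV_j$, an event of probability at least $s_j$.

The event $z\in\bI_j$ is the intersection of the event $z\in\bV_j$ with an event that depends only on the stage-$j$ choices at $z$. Those choices affect neither $\bU_{j+1}$ nor $\bI_j\setminus\{z\}$. So we may condition on $z\in\bV_j$ instead.

Given $(\bP_i)_{i>j}$, the expected size of $N(z)\cap\bI_j$ is $\eta\,\mathbf m_j(N(z))$. By \eqref{eq:conc} and (L1), this set is non-empty with conditional probability at most $\eta(C+1)+o(1)=\eps/8+o(1)$.

Since $z\in\bV_j$, we can have $z\notin\bU_{j+1}$ only if $z\in\bO_i$ for some $i>j$. Fix such an $i$ and condition on $(\bP_{i'})_{i'>i}$. Then $|\ND(z)\cap\bY_i|$ is a sum of independent indicators with mean $K\mathbf m_i(\ND(z))$. It is conditionally independent of the event $z\in\bV_j$, because $\ND(z)$ is disjoint from $\NS[z]$. When \eqref{eq:conc} holds for $S=\ND(z)$, its variance is at most $2K$, and Chebyshev's inequality bounds the probability of \eqref{eq:over} by $8/(\zeta'^2K)\le\eps/(12T)$. The total probability is at most $\eps/8+\eps/12+o(1)\le\eps/2$.
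\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:heavy}]
The number of points inserted into $B$ at the ends of stages is at most $\sum_j|\bP_j\cap B|$. This is a sum of independent indicators with mean $O(1)$, so it exceeds $M/2$ with probability $\e^{-\Omega(M)}$.

Now consider one round and a vertex $v\in B\cap S$. Let $X'$ be a possible outcome with $v\in X'$ and $|X'\cap B|>M/2$. Then $X'\setminus\{v\}$ is also admissible, and its energy is smaller by at least $2^{-T}(M-1)$. As $\lambda_v\le1$, such outcomes have total probability at most $\exp(-2^{-T}(M-1))$. There are $d^{O(1)}$ choices of the round and of $v$. So, except with probability $\e^{-\Omega(M)}$, every round that increases the number of points in $B$ leaves at most $M/2$ of them.

If neither exceptional event occurs, then $B$ never has more than $M$ points. The lemma follows since $M\ge\ln^2d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layout}]
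A \emph{spot} is a subgraph of $G$ with at most $2\Delta$ vertices and minimum degree at least $\Delta/k_0$. Take a maximal family of edge-disjoint spots. Call their edges dense and all other edges sparse. The blocks are the vertex sets of these spots, together with a singleton for each vertex that lies in none of them. Each spot containing a vertex uses at least $\Delta/k_0$ of its edges, so (i) holds. If (ii) failed, we would have a sparse subgraph on at most $2\Delta$ vertices with average degree at least $2\Delta/k_0$. It would contain a further spot, contradicting maximality.

For a vertex $u$, let
\[
\Gamma(u)\coloneqq\{z:|\NS(z)\cap N(u)|\ge\Delta/\sqrt{k_0}\}.
\]
Then $|\Gamma(u)|<5\Delta/\sqrt{k_0}$. Otherwise $N(u)$, together with $\lceil5\Delta/\sqrt{k_0}\rceil$ vertices of $\Gamma(u)$, would span at least $\frac52\Delta^2/k_0$ sparse edges, contrary to (ii).

To prove (iii), assign each vertex of $W$ to one of the parts $W_1,\dots,W_m$ independently and uniformly. Consider the family consisting of the blocks and all sets $N(u)$, $\ND(u)$, $\Gamma(u)$ and $\NS(z)\cap N(u)$. Each member has at most $2\Delta$ vertices, and each vertex lies in $O(\Delta^2)$ members. By Chernoff's bound, for a given member $S$ and a given $i$, the inequality
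\[
|S\cap W_i|\le\frac{|S\cap W|}m+\frac{\Delta}{mk_0}
\]
fails with probability $\exp(-\Omega(\Delta/(mk_0^2)))$. By the Lov\'asz Local Lemma, some partition satisfies all of these inequalities.

Since $\Delta/m\le d/\gamma$ and $k_0\le k\le3k_0$, properties (L1) and (L2) follow. For (L3), fix $u\in W_i$, and write $r_z\coloneqq|\NS[z]\cap N(u)\cap W_i|$ for $z\in W_i$. Every $r_z$ is $O(d)$, and $\sum_zr_z=O(d^2)$. Only $O(d/\sqrt{k_0})$ of these vertices $z$ lie in $\Gamma(u)$, and all the others have $r_z=O(d/\sqrt{k_0})$. Therefore $\sum_zr_z^2=O(d^3/\sqrt{k_0})$, which is at most $d^3k^{-1/3}$ for large $\Delta$.
\end{proof}

\end{document}
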